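\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{label=(\roman*),leftmargin=2.2em,itemsep=2pt,topsep=4pt}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{setup}[theorem]{Set-up}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\sE}{\mathsf E}
\newcommand{\sW}{\mathsf W}
\newcommand{\sN}{\mathsf N}
\newcommand{\sS}{\mathsf S}
\title{A sharp rigidity criterion for circle packings with doubly periodic combinatorics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the doubly periodic triangulations of the plane all of whose
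locally univalent circle packings are spirals. They are exactly those for
which the limit shape of large combinatorial balls is not a parallelogram.
No condition is placed on the growth or the ratios of the radii. When the
limit shape is a parallelogram, we construct further packings depending on
infinitely many parameters. Both halves follow from theorems on periodic
planar networks with bounded currents. The method also settles the Doyle
problem of Bobenko and Hoffmann for hexagonal circle patterns with constant
angles, and answers Schramm's question about square grid patterns that
cover the punctured plane.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Convergence proofs for discrete conformal maps often rest on a Liouville
theorem for an infinite lattice. Rodin and Sullivan~\cite{RS} used the
uniqueness of the embedded hexagonal circle packing. For vertex scaling,
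Lin and Liu~\cite{LL} use the fact that a flat conformal factor of
logarithmic growth on the triangular lattice is constant. In both
arguments an embedding supplies a priori control of the scales. The
underlying question is which discrete entire functions without critical
points exist when there is no such control. We study it for circle
packings with arbitrary periodic combinatorics.

Let $\mathcal T$ be a locally finite simplicial triangulation of $\RR^2$,
invariant under a lattice $\Gamma$. A positive function $r$ on its
vertices makes each face a Euclidean triangle with side lengths
$r(x)+r(y)$. It is a \emph{locally univalent packing} if the angles at
every vertex add up to $2\pi$. It is a \emph{spiral} if, for each
$e\in\Gamma$, the ratio $r(x+e)/r(x)$ does not depend on $x$. Spirals are
the discrete linear and exponential maps.

\paragraph{Previous work.}
Embedded infinite packings are rigid in great generality; see
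He~\cite{He}. Immersed ones have been studied on a few particular
lattices. Doyle conjectured that the hexagonal triangulation has only
spirals \cite[Open Question~14.9]{St}. Beardon, Dubejko and
Stephenson~\cite{BDS} treated coherent hexagonal packings, and Callahan and
Rodin~\cite{CR} studied the value distribution of general ones. Hua and
Zhou~\cite[Theorem~1.5]{HZ} obtain a spiral when the ratios of adjacent
radii are bounded below in one lattice direction. They compare a packing
with its translates and apply recurrence. Translated differences also
drive the rigidity theorems for vertex scaling in \cite{WGS,LSW,LL}.

The square grid behaves differently. Schramm~\cite{Sch} found an entire
orthogonal circle pattern, a discrete error function, which is not a
spiral. He asked whether a pattern whose surface is the universal cover of
$\CC\setminus\{0\}$ must be a spiral; the question is recalled in
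\cite{HZ}. Bobenko and Hoffmann~\cite{BH} looked for an error function
among hexagonal patterns with constant angles, found none, and left the
Doyle problem for these patterns open. I know of no earlier criterion that
tells the two kinds of lattice apart.

The equations resemble Euler--Lagrange equations of linear growth, whose
Bernstein property is studied by Bildhauer and Fuchs~\cite{BF}. Two ideas
below come from that continuous theory. The flux along steep level curves
is used as by Jenkins and Serrin~\cite{JS}, and the special role of
triangles and quadrilaterals is known for planar anisotropic
perimeters~\cite{NP}. Conjugate functions on planar networks go back to
\cite{BSST}. Our form of the circle equations and their convex potentials
is that of Bobenko and Springborn~\cite{BS}.

\paragraph{The main result.}
For $z\in\RR^2$ let $|z|_{\mathcal T}$ be the limit of $1/n$ times the
graph distance between vertices nearest to $0$ and to $nz$. This is a
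norm. Its unit ball is the \emph{limit shape} of $\mathcal T$.

\begin{theorem}\label{thm:intro}
Let $\mathcal T$ be a doubly periodic triangulation of the plane.
\begin{enumerate}
\item If its limit shape is not a parallelogram, every locally univalent
packing of $\mathcal T$ is a spiral.
\item If its limit shape is a parallelogram, $\mathcal T$ has locally
univalent packings that are not spirals. They include a family with
infinitely many independent real parameters.
\end{enumerate}
\end{theorem}

The hexagonal triangulation falls under (i), and in that case the
assertion is Doyle's conjecture. The square grid with a vertex of degree
four added in every square has the $\ell^1$ ball as its limit shape. So
the analogue of the conjecture already fails for this tangency pattern.

We deduce the theorem from two results on nonlinear networks. Each
periodic planar network with bounded currents has a polygon $P$ of
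possible mean currents. All its entire solutions are affine if $P$ has at
least five sides (Theorem~\ref{thm:rigid}). Other solutions exist if $P$
is a parallelogram and the currents saturate exponentially
(Theorem~\ref{thm:flex}). Theorems~\ref{thm:BH} and~\ref{thm:schramm}
answer the questions of Bobenko--Hoffmann and Schramm. We do not treat
the remaining polygons, which never arise from packings. Nor do we treat
vertex scaling, which is not a network of this kind.

\paragraph{The proof.}
Let $u$ be the logarithm of the radii. Its conjugate $h$, which records
directions, is Lipschitz even when $u$ grows very fast. The bounded
function $h(\cdot+e)-h$ increases along each level curve of
$u(\cdot+e)-u$. Hence a typical level curve crosses only $o(R)$ edges of
moderate gradient within distance $R$. If $P$ has five or more sides, the
remaining edges force the curve to run along a ray on which $h$ has
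extremal slope. There is one such ray for every side of $P$, and together
they contradict the maximum principle.

For a parallelogram we first build a conserved current whose potential
resembles $|x|-|y|$. We then find a function $u$ whose total convex
duality gap with this current is finite. A minimizer of the gap solves
the equation.

\paragraph{Organization.}
Section~\ref{sec:prelim} introduces networks, tracks and affine solutions.
Section~\ref{sec:curves} contains three lemmas on level curves.
Sections~\ref{sec:rigid} and~\ref{sec:flex} prove the two network
theorems. Section~\ref{sec:patterns} treats circle patterns, and
Section~\ref{sec:main} proves Theorem~\ref{thm:intro}.

\section{Preliminaries}\label{sec:prelim}

\begin{setup}\label{setup}
Let $G$ be a connected plane graph with polygonal edges, invariant under
a lattice $\Gamma\subset\RR^2$ with finite quotient, whose faces are
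interiors of simple polygons. Identify each face with an interior point,
chosen equivariantly. An oriented edge $a$ has a tail $a^-$, a head $a^+$,
a reverse $\bar a$, a left face $a^L$ and a right face $a^R$. For $u$ on
vertices and $h$ on faces put
\[
 du(a)=u(a^+)-u(a^-),\qquad d^*h(a)=h(a^R)-h(a^L).
\]
A \emph{network} is a $\Gamma$-invariant family of bounded $C^1$
functions $\varphi_a:\RR\to\RR$ with $\varphi_a'>0$, $\varphi_a(0)=0$ and
$\varphi_{\bar a}(t)=-\varphi_a(-t)$. A \emph{solution} is a function $u$
such that
\begin{equation}\label{eq:network}
 \sum_{a^-=x}\varphi_a(du(a))=0\qquad\text{at every vertex }x.
\end{equation}
It is \emph{affine} if $du$ is $\Gamma$-invariant. By
\eqref{eq:network}, a solution has a \emph{conjugate} $h$ with
$d^*h(a)=\varphi_a(du(a))$, unique up to a constant.
\end{setup}

Put $\ell(a)=\sup\varphi_a>0$. A function $h$ on faces is
\emph{admissible} if $d^*h\le\ell$, and \emph{strict} if $d^*h<\ell$.
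Conjugates are strict. A function has \emph{slope} $q\in\RR^2$ if it
increases by $q\cdot e$ under each translation $e\in\Gamma$. Let $P$ be the
set of slopes of admissible functions, and put
\[
 \|z\|=\sup_{q\in P}q\cdot z .
\]
We do not assume that $\|-z\|=\|z\|$.

The \emph{step} across $a$ goes from $a^L$ to $a^R$ and has length
$\ell(a)$. A \emph{dual path} is a sequence of consecutive steps. A dual
path from $f$ to $f+e$, where $e\in\Gamma$, has length at least $\|e\|$.
In the case of equality, every admissible $h$ whose slope maximizes
$q\cdot e$ is \emph{tight} on the path, that is, $d^*h=\ell$ at each
step. For $e\ne0$, the translates of such a path by $\ZZ e$ form a
\emph{track} of class $e$. By tightness a track visits no face twice. It
is \emph{basic} if it lifts a simple dual cycle of the torus
$\RR^2/\Gamma$. The distinct translates of a basic track share no face and
cut the plane into strips of bounded width.

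\begin{lemma}\label{lem:polygon}
The set $P$ is a compact convex polygon with $0$ in its interior. The
primitive outer normal of each side is the class of a basic track. Every
nonzero $e\in\Gamma$ has a positive multiple that is the class of a
track. The least length of a dual path from $f$ to $f'$ is
$\|f'-f\|+O(1)$.
\end{lemma}

\begin{proof}
A finite system of difference inequalities is solvable exactly when it
has no negative simple cycle. Applied to $h(f)-q\cdot f$ on the torus,
this shows that $P$ is defined by
\begin{equation}\label{eq:cycles}
 q\cdot[\gamma]\le\ell(\gamma)\qquad\text{for all simple dual cycles }\gamma,
\end{equation}
where $[\gamma]\in\Gamma$ is the homology class. There are finitely many
such cycles. Their lengths are positive, their nonzero classes are
primitive, and these classes positively span the plane. This gives the
first two assertions.

Tracks belonging to the normals $e,e'$ of adjacent sides cross, so they
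share a face. Concatenating periods from that face gives a path of
displacement $ne+n'e'$ and length $n\|e\|+n'\|e'\|=\|ne+n'e'\|$ for all
integers $n,n'\ge0$. The last two assertions follow.
\end{proof}

Let $u,u'$ be solutions with conjugates $h,h'$, and put $v=u'-u$ and
$w=h'-h$. Then $d^*w(a)$ has the sign of $dv(a)$. The former sums to zero
over the edges leaving a vertex, and the latter sums to zero around a
face. So both $v$ and $w$ obey the \emph{maximum principle}: a vertex or
face has a neighbor of larger value if and only if it has one of smaller
value.

Extend $v$ to a continuous piecewise linear function on the plane, linear
in arclength on each edge. For $s$ outside a countable set, $\{v=s\}$ is a
properly embedded $1$-manifold. We use only such levels. A component that
meets an edge is a \emph{level curve}, oriented with $\{v>s\}$ on its
left. It crosses each edge at most once and defines a dual path along
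which $w$ strictly increases. Therefore it is not closed, and it leaves
every compact set in both directions.

\begin{proposition}\label{prop:affine}
For $q\in\operatorname{int}P$ there is an affine solution $u_q$, unique
up to a constant, whose conjugate $h_q$ has slope $q$. These are all the
affine solutions. If $h_q$ is normalized to vanish at a fixed face, then
\begin{equation}\label{eq:lipschitz}
 |h_q(f)-h_{q'}(f)-(q-q')\cdot f|\le C|q-q'|.
\end{equation}
\end{proposition}

Thus $q\mapsto h_q$ extends to all of $P$. The extended functions are
admissible and satisfy \eqref{eq:lipschitz}.

\begin{proof}
Put $F_a^*(J)=\int_0^J\varphi_a^{-1}$. Minimize $\sum F_a^*(d^*h(a))$, with
one term for each edge of $G/\Gamma$, over admissible $h$ of slope $q$.
A strict competitor exists because $q$ is an interior point. The
derivative of $F_a^*$ is infinite at both ends of its domain, so the
minimizer is strict. Its Euler--Lagrange equation says that
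$\varphi_a^{-1}(d^*h(a))$ sums to zero around each face. This form is
therefore $du_q$ for an affine solution $u_q$. Conversely, the conjugate
of an affine solution stays admissible when multiplied by a number
slightly larger than $1$. Its slope is thus an interior point of $P$.

Let $v,w$ be the differences of two affine solutions and of their
conjugates, the latter having slopes $q,q'$. The form $dv$ is a
circulation on the dual graph of the torus. So a step with $dv>0$ lies on
a simple cycle $\gamma$ of such steps. Along $\gamma$ the function $w$
increases at each step, by $(q-q')\cdot[\gamma]$ in total. Hence
$|d^*w|\le C|q-q'|$. This proves uniqueness and \eqref{eq:lipschitz}.
\end{proof}

For functions $U$ on vertices and $k$ on faces with slopes $p$ and $q$,
the intersection pairing of the torus gives
\begin{equation}\label{eq:pairing}
 \sum_{a\in G/\Gamma}dU(a)\,d^*k(a)
 =\operatorname{Area}(\RR^2/\Gamma)\,(p_2q_1-p_1q_2).
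\end{equation}

Finally, regard a conjugate $h$ as constant on each face. A
\emph{blow-down} of $h$ is a locally uniform limit $H$ of $h(R_nz)/R_n$
with $R_n\to\infty$. By Lemma~\ref{lem:polygon} and Arzel\`a--Ascoli, every
sequence $R_n\to\infty$ has a subsequence along which the limit exists,
and
\begin{equation}\label{eq:blowdown}
 H(0)=0,\qquad H(z')-H(z)\le\|z'-z\|.
\end{equation}

\section{Level curves of translated differences}\label{sec:curves}

In this section $u$ is a solution with conjugate $h$, the vector
$e\in\Gamma$ is nonzero, and
\begin{equation}\label{eq:vw}
 v=u(\cdot+e)-u,\qquad w=h(\cdot+e)-h .
\end{equation}
Since $d^*h$ is bounded, so is $w$. Given $M>0$, call an edge $a$
\emph{steep} if $du(a)$ and $du(a+e)$ are both greater than $M$ or both
less than $-M$. Call it \emph{shallow} otherwise. Let $D_R$ be the disk of
radius $R$ about $0$.

\begin{lemma}\label{lem:shallow}
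Suppose that $dv(a_0)>0$, and let $I\subset(v(a_0^-),v(a_0^+))$ be an
open interval of length at most $1$. Let $\gamma_s$ be the level curve
of $v$ at level $s\in I$ that crosses $a_0$. For every $M$ and every
sequence $R_n\to\infty$ there is an $s\in I$ such that, along a
subsequence, $\gamma_s$ crosses only $o(R_n)$ shallow edges meeting
$D_{R_n}$.
\end{lemma}

Each half of $\gamma_s$ crosses at least $cR_n$ edges in $D_{R_n}$. So
each half crosses steep edges.

\begin{proof}
Orient the edges so that $dv\ge0$. Let $\mu(a)$ be the measure of the set
of $s\in I$ for which $\gamma_s$ crosses $a$. Then
$\mu(a)\le\min(1,dv(a))$. Since $w$ increases along each $\gamma_s$,
\[
 \sum_a\mu(a)\,d^*w(a)\le2\sup|w|.
\]
For shallow $a$, the interval $[du(a),du(a+e)]$ has length $dv(a)$ and
meets $[-M,M]$. Hence $d^*w(a)\ge c_M\min(1,dv(a))\ge c_M\mu(a)$, where
$c_M>0$ is a lower bound for all $\varphi_a'$ on $[-M-1,M+1]$. Thus
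$\sum\mu(a)^2<\infty$, the sum being over shallow edges.

Only $O(R^2)$ edges meet $D_R$. Cauchy--Schwarz, applied outside a large
fixed finite set, shows that the sum of $\mu(a)$ over the shallow ones is
$o(R)$. This sum is the integral over $I$ of the number in the statement.
Fatou's lemma completes the proof.
\end{proof}

\begin{lemma}\label{lem:steep}
Suppose that $P$ has at least five sides. Given $e$ and $\varepsilon>0$,
there is an $M_0$ with the following property. If $u$ is a solution and
its ranges on the edges $a$ and $a+e$ share an interval of length $M_0$,
then for a face $f$ adjacent to $a$ one of the following holds.
\begin{enumerate}
\item There is a dual path from $f$ to $f+e$ of length at most
$w(f)+\varepsilon$ whose first step crosses $a$ or $\bar a$. In
particular $w(f)\ge\|e\|-\varepsilon$.
\item $w(f)\le-\|-e\|+\varepsilon$.
\end{enumerate}
\end{lemma}

The reason is that two nearly tight level curves of $u$ at one level
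cannot come close to each other.

\begin{proof}
Take counterexamples $u_n$ with common intervals of length
$M_n\to\infty$. After translating and passing to a subsequence, we may
assume that $a$ is fixed and that each conjugate $h_n$ vanishes at $a^L$.

\emph{A level whose curves are nearly tight.}
For given $R$, the common interval contains a level at distance at least
$cM_n/R^2$ from the values of $u_n$ at all endpoints of edges meeting
$D_R$. Choose $R_n\to\infty$ so slowly that
\[
 R_n^2\max_b\bigl(\ell(b)-\varphi_b(cM_n/R_n^2)\bigr)\longrightarrow0,
\]
and let $t_n$ be such a level for $R_n$. On every arc of $\{u_n=t_n\}$ in
$D_{R_n}$, the increment of $h_n$ then equals the length of the dual path
up to $o(1)$. Decreasing $R_n$ slightly, we may assume that the level set
is transverse to $\partial D_{R_n}$.

Fix an edge path $S$ containing $a$ and $a+e$, and consider the crosscuts
of $D_{R_n}$ in the level set that meet $S$. Suppose that there is only
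one. It crosses both $a$ and $a+e$. If it crosses $a$ first, starting from
$f$, then it later visits $f+e$, and (i) holds for large $n$. If it
crosses $a+e$ first, starting from $f+e$, then it later visits $f$, and
(ii) holds. So for large $n$ there are at least two crosscuts.

\emph{Two crosscuts leave room for only four vertices.}
Choose two that are met consecutively along $S$. Between these meeting
points $u_n-t_n$ has constant sign on $S$. Hence the initial and terminal
points of the two crosscuts alternate around the circle. Divide them by
$R_n$ and pass to limits $z_1,z_2,z_3,z_4$ in weak counterclockwise order,
with $z_1,z_3$ terminal. Both crosscuts pass within bounded distance of
$0$. By Lemma~\ref{lem:polygon}, the values of $h_n/R_n$ at the four
points tend to $\|z_1\|,-\|-z_2\|,\|z_3\|,-\|-z_4\|$. Admissibility now
gives
\[
 \|z_i\|+\|-z_j\|\le\|z_i-z_j\|\qquad(i=1,3;\ j=2,4).
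\]
So $z_i$ and $-z_j$ lie in the normal cone of a single vertex of $P$,
namely any vertex maximizing $q\cdot(z_i-z_j)$.

These cones have opening less than $\pi$, so $z_i\ne z_j$. The
counterclockwise angles $\vartheta_k$ from $z_k$ to $z_{k+1}$ therefore lie
in $(0,2\pi)$, and their sum is $2\pi$. Rotations through
$\vartheta_k-\pi\in(-\pi,\pi)$ carry $z_1$ successively to
$-z_2,z_3,-z_4,z_1$. Each rotation stays in one normal cone, and the total
angle is $-2\pi$. Thus four normal cones cover the plane. This is
impossible when $P$ has five or more vertices.
\end{proof}

The last lemma lets us start a level curve on a track. Its use of
$K_{3,3}$ is modeled on Tutte~\cite{Tu}.

\begin{lemma}\label{lem:start}
Let $T$ be a track. If $v$ is constant on the boundary of every face of
every translate of $T$, then $v$ is constant.
\end{lemma}

\begin{proof}
Suppose that $dv(a)\ne0$. Choose translates $T_0,T_1$ far from $a$ on
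opposite sides of it. The function $v$ has a single value on the vertices
of the faces of each $T_i$. Redefine $v$ to have this value on the far side
of $T_i$. The maximum principle still holds. Subtract a constant so that
the value on $T_0$ is $0$.

By the maximum principle, every component of the subgraphs $\{v>0\}$ and
$\{v<0\}$ is infinite. All but at most one lie in the strip between $T_0$
and $T_1$. Each of these meets all distant cross-sections at one end of
the strip. The cross-sections have bounded size, so there are finitely
many components.

Consider the vertices at which $v$ vanishes and all of whose neighbors
have value $0$. Let $Z$ be the component of this set that contains a
half-plane beyond $T_0$. Let $Z'$ consist of the vertices outside $Z$
adjacent to $Z$. A vertex of $Z'$ has value $0$ and a neighbor of nonzero
value, so it has neighbors of both signs. Three vertices of $Z'$ cannot be
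adjacent to the same positive component and the same negative component,
since together with $Z$ they would give a $K_{3,3}$ minor. Hence $Z'$ is
finite. As $G$ has one end, $Z$ contains all but finitely many vertices.
This contradicts the existence of an infinite component on which
$v\ne0$.
\end{proof}

\section{Rigidity for polygons with at least five sides}\label{sec:rigid}

Throughout this section $P$ has at least five sides. We first dispose of
solutions that are affine in one direction. We then attach an extremal
ray to each side of $P$.

\begin{lemma}\label{lem:oneperiod}
If $u$ is a solution and $u(\cdot+e)-u$ is constant for one nonzero
$e\in\Gamma$, then $u$ is affine.
\end{lemma}

\begin{proof}
Replace $e$ by a multiple so that $e$ and $-e$ are classes of tracks. The
functions $v,w$ of \eqref{eq:vw} are constant. Strictness of $h$ on the
two tracks gives $-\|-e\|<w<\|e\|$. For small $\varepsilon$ both
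alternatives of Lemma~\ref{lem:steep} fail, so $|du|\le M_0+|v|$. For
large $M$ there are then no steep edges with respect to any
$e'\in\Gamma$. By Lemma~\ref{lem:shallow}, $u(\cdot+e')-u$ is constant.
\end{proof}

\begin{proposition}\label{prop:rays}
Let $u$ be a solution that is not affine, and let $H$ be a blow-down of
its conjugate. If $e$ is an outer normal of a side $\sigma$ of $P$, then
\begin{equation}\label{eq:rays}
 H(te)=t\|e\|\ \text{ for all }t>0,\qquad\text{or}\qquad
 H(-te)=-t\|e\|\ \text{ for all }t>0 .
\end{equation}
\end{proposition}

\begin{proof}
We follow a level curve for the translation $Ne$, show that it is
asymptotically parallel to $e$, and add up the increments of $h$ along
it. Below, $C$ is independent of $N$.

Rescale $e$ so that $e$ and $-e$ are classes of tracks. Let $\eta$ be the
difference of two admissible functions whose slopes are the endpoints of
$\sigma$. It is invariant under $e$, and it differs by a bounded function
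from a nonzero linear form. Choose a linear form $\xi$ with $\xi(e)=1$.
Then
\begin{equation}\label{eq:coordinates}
 |f-f'|\le C\bigl(1+|\xi(f)-\xi(f')|+|\eta(f)-\eta(f')|\bigr).
\end{equation}
Let $R_n$ be a sequence defining $H$. Fix $t>0$ and an integer $N\ge1$.
Put $E=Ne$, and define $v,w$ and steepness using $E$.

\emph{Choice of the curve.}
By Lemma~\ref{lem:oneperiod}, $v$ is not constant. By
Lemma~\ref{lem:start}, some face $f_0$ on a track of class $-e$ has an
edge $a_0$ with $a_0^L=f_0$ and $dv(a_0)>0$. Strictness on this track gives
$w(f_0)>-\|-E\|$. The lengths of dual paths form a discrete set. So we may
choose $\varepsilon\in(0,1)$ such that $w(f_0)>-\|-E\|+\varepsilon$ and no
dual path has length in $(\|E\|,\|E\|+\varepsilon]$.

Let $M_0$ be given by Lemma~\ref{lem:steep} for $E$ and $\varepsilon$. Fix
$I$ as in Lemma~\ref{lem:shallow}, and put $M=M_0+\sup_I|s|$. Apply that
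lemma to the radii $KR_n$, where $K$ is large in terms of $t$ and the
constant in \eqref{eq:coordinates}. Pass to the resulting subsequence, and
let $\gamma$ be the half of $\gamma_s$ that starts at $f_0$.

Suppose that $\gamma$ steps across a steep edge $a$. Since
$v(a^-)<s<v(a^+)$, the range of $u$ on $a$ and the range of $u-s$ on $a+E$
are nested. Both have length greater than $M$. So the ranges of $u$ on $a$
and $a+E$ share an interval of length $M_0$. Since $w\ge w(f_0)$ on
$\gamma$, alternative (ii) of Lemma~\ref{lem:steep} is excluded, and (i)
holds. There is at least one steep edge on $\gamma$, so from some point on
\begin{equation}\label{eq:wlarge}
 w\ge N\|e\|-1\quad\text{along }\gamma .
\end{equation}

\emph{The curve has little transverse motion.}
Suppose first that $w>\|E\|$ somewhere on $\gamma$. From there on,
$\gamma$ avoids all tracks of class $e$, because $w<\|E\|$ on them. It
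stays in one strip, where the oscillation of $\eta$ is at most $C$.

Otherwise $w\le\|E\|$ on $\gamma$. Each path supplied by (i) then has
length exactly $\|E\|$. The two functions defining $\eta$ are tight on it,
so $\eta$ does not change across steep edges of $\gamma$. The variation of
$\eta$ along $\gamma$ within $D_{KR_n}$ is therefore $o(R_n)$.

\emph{Summation over first passages.}
Discard an initial segment, so that \eqref{eq:wlarge} and one of these
two conclusions hold from the first face $g_0$. Put
$m=\lfloor tR_n/N\rfloor$, and follow $\gamma$ until $|\xi-\xi(g_0)|$ first
reaches $mN$. By \eqref{eq:coordinates}, for large $n$ this happens before
$\gamma$ leaves $D_{KR_n}$.

Suppose that for infinitely many $n$ it happens on the positive side. For
$0\le k\le m$ let $g_k$ be the first face with $\xi\ge\xi(g_0)+kN$. Then
$|\xi(g_{k+1})-\xi(g_k+E)|\le C$. Since $h$ is Lipschitz,
\eqref{eq:coordinates} gives
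\begin{equation}\label{eq:passage}
 h(g_{k+1})-h(g_k)\ge w(g_k)-C-C|\eta(g_{k+1})-\eta(g_k)| .
\end{equation}
In both cases above, summation yields
$h(g_m)-h(g_0)\ge m(N\|e\|-C)-o(R_n)$, and $g_m=tR_ne+o(R_n)$. Hence
$H(te)\ge t(\|e\|-C/N)$.

On the negative side, let $g_k$ be the first face with
$\xi\le\xi(g_0)-kN$, and compare $g_{k+1}+E$ with $g_k$. The same
computation gives $H(-te)\le-t(\|e\|-C/N)$.

Let $N\to\infty$. By \eqref{eq:blowdown}, one of the equalities in
\eqref{eq:rays} holds at the given $t$, and it then holds at all smaller
values. One of them holds for arbitrarily large $t$, and hence for all
$t$.
\end{proof}

\begin{theorem}\label{thm:rigid}
If $P$ has at least five sides, every solution of \eqref{eq:network} is
affine.
\end{theorem}

With Proposition~\ref{prop:affine}, this identifies the space of all
solutions modulo constants with $\operatorname{int}P$.

\begin{proof}
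Suppose that $u$ is not affine, and let $H$ be a blow-down of its
conjugate. Call a side positive or negative according as the first or the
second alternative in \eqref{eq:rays} holds. Apply \eqref{eq:blowdown} to
$z$ and $\pm te$, and let $t\to\infty$. This gives, for all $z$,
\[
 H(z)\ge\min_{q\in\sigma}q\cdot z\quad(\sigma\text{ positive}),\qquad
 H(z)\le\max_{q\in\sigma'}q\cdot z\quad(\sigma'\text{ negative}).
\]
So no line strictly separates a positive side from a negative side, and
any two such sides meet. If a positive $\sigma$ and a negative $\sigma'$
both existed, they would meet each other and every side would meet one
of them. Then $P$ would have at most four sides. Thus all sides have the
same sign.

Choose five vertices of $P$, and let $q_0$ be an interior point of the
small pentagon bounded by their diagonals. Every open half-plane bounded by
a line through $q_0$ contains two of these vertices, and hence a whole
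side of $P$. Consequently $H(z)-q_0\cdot z$ is positive for all $z\ne0$, or
negative for all $z\ne0$.

On the other hand, $u-u_{q_0}$ is not constant, so it has a level curve.
The function $h-h_{q_0}$ is bounded below on one half of this curve and
bounded above on the other. Both halves meet every large circle. So
$H(z)-q_0\cdot z$ takes a nonnegative value and a nonpositive value on the
unit circle, a contradiction.
\end{proof}

\section{Non-affine solutions for parallelograms}\label{sec:flex}

We now assume that
\begin{equation}\label{eq:tails}
 \varphi_a'\le C,\qquad \ell(a)-\varphi_a(t)\le Ce^{-t}\quad(t\ge0).
\end{equation}

\begin{theorem}\label{thm:flex}
If $P$ is a parallelogram and \eqref{eq:tails} holds, then
\eqref{eq:network} has a family of non-affine solutions with infinitely
many independent real parameters.
\end{theorem}

The parameters are the limiting currents through infinitely many parallel
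strips; see \eqref{eq:parameters}.

Replacing $\varphi_a(t)$ by $\varphi_a(t+du_q(a))-\varphi_a(du_q(a))$
subtracts $u_q$ from all solutions and translates $P$ by $-q$. After this
and an orientation-preserving linear change of coordinates $z=(x,y)$, we
may assume that $P=[-1,1]^2$. Its primitive normals in $\Gamma$ are
$\pm e_1=(\pm\alpha,0)$ and $\pm e_2=(0,\pm\beta)$.

We first describe the side $q_1=1$. Call an oriented edge \emph{critical}
if the step across it lies on a basic track of class $e_1$. Call an edge
\emph{free} if neither of its orientations is critical. Every admissible
function with slope on this side is tight on the critical edges.

\begin{lemma}\label{lem:side}
\begin{enumerate}
\item There is a function $Y=y+O(1)$ on vertices such that $dY$ is
$\Gamma$-invariant, positive on critical edges and zero on free edges.
\item For $|\lambda|<1$ there is a function $U_\lambda$ on vertices such
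that $dU_\lambda$ is $\Gamma$-invariant and
\[
 \varphi_a(dU_\lambda(a))=d^*h_{(1,-\lambda)}(a)\ \text{ for free }a,
 \qquad |dU_\lambda|\le C\log\frac2{1-|\lambda|}\ \text{ on all edges}.
\]
The first coordinate $p(\lambda)$ of its slope is nondecreasing in
$\lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each simple cycle that lifts to a basic track of class $e_1$, number
the strips between its lifts from bottom to top. Add these finitely many
numberings and normalize the sum. This proves (i).

For $q=(1,0)$, equality in \eqref{eq:cycles} holds only for these cycles.
So we may lower $\ell$ slightly on all free edges without violating
\eqref{eq:cycles}. This gives an admissible $k$ of slope $(1,0)$ and a
$c>0$ with $d^*k\le\ell-c$ on free edges.

Assume that $\lambda\ge0$; the other case uses the other endpoint of the
side. Put $\varepsilon=1-\lambda$, $q=(1,-\lambda)$ and
\[
 m=h_q-\varepsilon k-(1-\varepsilon)h_{(1,-1)} .
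\]
Then $m$ has slope $0$, and $d^*m$ vanishes on critical edges. By
\eqref{eq:lipschitz}, $|d^*m|\le C\varepsilon$. Let
$u=u_{(1-\delta,-\lambda)}$, where $\delta>0$ is much smaller than
$\varepsilon$. Orient the free edges so that $du\ge0$. By
\eqref{eq:pairing},
\[
 \sum_{a\in G/\Gamma\text{ free}}du(a)\,d^*m(a)=0 .
\]
We have $d^*h_q(a)=\varphi_a(du(a))+O(\delta)$. So by \eqref{eq:tails},
$d^*m(a)\ge c\varepsilon/2$ whenever $du(a)\ge L:=C_1\log(2/\varepsilon)$,
for a large constant $C_1$. Every other term of the sum is at least
$-C\varepsilon L$. Hence $du\le CL$ on all free edges.

As $\delta\to0$, the restriction of $du$ to the free edges therefore
converges to $\varphi_a^{-1}(d^*h_q(a))$. Restriction is a linear map on
the finite-dimensional space of $\Gamma$-invariant differentials. Its image
is closed, and it has a bounded right inverse on this image. This gives
$U_\lambda$.

Finally apply \eqref{eq:pairing} to $U_\lambda-U_{\lambda'}$ and
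$h_{(1,-\lambda)}-h_{(1,-\lambda')}$. Critical edges contribute $0$ and
free edges contribute nonnegative terms. Thus
$(p(\lambda)-p(\lambda'))(\lambda-\lambda')\ge0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
We construct a strict function $h^0$, then a function $\Psi$ with finite
duality gap relative to it, and finally minimize the gap. Label the sides
$q_1=1$, $q_1=-1$, $q_2=-1$, $q_2=1$ by $\sE,\sW,\sN,\sS$, after the parts
of the plane in which they will be used. For each side $\sigma$ fix a basic
track $T^\sigma$ in the class of its normal, and a face $f_\sigma$ on it.

\emph{A saddle built from affine conjugates.}
Going around $\partial P$, choose a continuous function $\kappa$ on
$\sN\cup\sE\cup\sS$ such that $\kappa(q)-h_q(f_\sigma)$ is constant on each
of these three sides. On $\sW$ put $\kappa(q)=h_q(f_{\sW})+\psi(q_2)$.
Continuity prescribes $\psi(\pm1)$. We take $\psi$ continuous, with slope
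$(n+2)\beta$ on $[-1,-\lambda_0]$ and slope $n\beta$ on $[-\lambda_0,1]$.
Its increment is $2\beta(n+1-\lambda_0)$, so suitable $n\in\ZZ$ and
$\lambda_0\in(-1,1)$ exist. Extend $\kappa$ to a Lipschitz function on $P$.

Extend $\lambda_0$ to any strictly increasing sequence
$(\lambda_i)_{i\in\ZZ}$ with limits $\lambda_{\pm\infty}=\pm1$ and with
$1-|\lambda_i|$ comparable to $2^{-|i|}$. Constants may now depend on this
sequence. Define $\Lambda_0=0$ and
$\Lambda_i-\Lambda_{i-1}=i(\lambda_i-\lambda_{i-1})$; the limits
$\Lambda_{\pm\infty}$ are finite. For $i,j\in\ZZ\cup\{\pm\infty\}$ put
\[
 h_{ij}=h_{(\lambda_i,-\lambda_j)}-\kappa(\lambda_i,-\lambda_j)
        -\alpha\Lambda_i+\beta\Lambda_j .
\]
By \eqref{eq:lipschitz}, uniformly in the indices and in the face $(x,y)$,
\begin{equation}\label{eq:increments}
 \begin{aligned}
 h_{ij}-h_{i-1,j}&=(\lambda_i-\lambda_{i-1})\,(x-\alpha i+O(1)),\\
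 h_{ij}-h_{i,j-1}&=-(\lambda_j-\lambda_{j-1})\,(y-\beta j+O(1)).
 \end{aligned}
\end{equation}
With $i,j$ ranging over $\ZZ$, define
\[
 h^0=\max_i\min_jh_{ij},\quad
 h^{\sE}=\min_jh_{\infty,j},\quad h^{\sW}=\min_jh_{-\infty,j},\quad
 h^{\sN}=\max_ih_{i,\infty},\quad h^{\sS}=\max_ih_{i,-\infty}.
\]
By \eqref{eq:increments}, the extrema are attained at indices with
$\alpha i=x+O(1)$ and $\beta j=y+O(1)$. So $h^0$ is locally formed by maxima
and minima of finitely many strict functions, and it is strict. Summing
the tails in \eqref{eq:increments} gives
\begin{equation}\label{eq:close}
 |h^0-h^{\sE}|\le C2^{-x/\alpha}\quad(x\ge0),\qquad
 |h^0-h^{\sN}|\le C2^{-y/\beta}\quad(y\ge0),
\end{equation}
and likewise for $\sW$ and $\sS$ in the opposite half-planes.

\emph{The limiting functions change only on tracks.}
By the choice of $\kappa$ and $\Lambda_j$, the difference
$D_j=h_{\infty,j}-h_{\infty,j-1}$ vanishes at $f_{\sE}+je_2$. By tightness
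it vanishes on all of $T_j=T^{\sE}+je_2$. It equals
$-k\beta(\lambda_j-\lambda_{j-1})$ on $T_j+ke_2$. It is the limit of the
functions $h_{ij}-h_{i,j-1}$, which are invariant under $e_1$ and obey the
maximum principle. So on each strip it lies between its boundary values.
Thus $D_j\le0$ above $T_j$ and $D_j\ge0$ below it, and
\begin{equation}\label{eq:strips}
 h^{\sE}=h_{\infty,j}\quad\text{on the closed strip between }T_j
 \text{ and }T_{j+1}.
\end{equation}
The same argument applies to $h^{\sN}$ and $h^{\sS}$, with the tracks
$T^{\sN}+ie_1$ and $T^{\sS}+ie_1$. It applies to $h^{\sW}$ with the tracks
$T^{\sW}+(j+n)e_2$ for $j\le0$ and $T^{\sW}+(j+n+2)e_2$ for $j\ge1$.

\emph{The duality gap.}
For $t\in\RR$ and $J\in[-\ell(\bar a),\ell(a)]$ put
\[
 g_a(t,J)=\int_0^t\varphi_a-Jt+F_a^*(J)\ \ge\ 0 .
\]
This is convex in $t$. By \eqref{eq:tails}, $\varphi_a^{-1}$ has at most
logarithmic singularities, so $F_a^*$ is H\"older continuous of exponent
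$1/2$ on the closed interval. From \eqref{eq:tails} we also get
\begin{equation}\label{eq:gap}
 c\,(\varphi_a(t)-\varphi_a(t'))^2\le g_a(t,\varphi_a(t'))\le C(t-t')^2,
 \qquad g_a(t,\ell(a))\le Ce^{-t}\quad(t\ge0).
\end{equation}
Let $\mathcal G(u)=\sum_ag_a(du(a),d^*h^0(a))$, with one term for each
unoriented edge.

\emph{A trial function in one sector.}
Let $U_j=U_{\lambda_j}$, normalized to vanish at a vertex nearest to
$(0,\beta j)$. Then $|dU_j|\le C(1+|j|)$. On the strip between $T_j$ and
$T_{j+1}$ we have $U_j=p(\lambda_j)x+O(1+|j|)$. At the vertices of this
strip with $x\ge1$, define
\[
 \Psi^{\sE}=U_j+\Phi(x,Y),\qquad \Phi(x,Y)=Y\,(x+Y^8)^{1/4}.
\]
Write $B=(x+y^8)^{1/4}$, so that $B\ge\max(x^{1/4},y^2)$. For $Y=y+O(1)$,
\[
 cB\le\partial_Y\Phi\le CB,\qquad |\partial_x\Phi|\le C(1+|y|)B^{-3}.
\]

A free edge lies in one strip and has $dY=0$. By \eqref{eq:strips} and
\eqref{eq:gap}, its gap relative to $h^{\sE}$ satisfies
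\[
 g_a(d\Psi^{\sE}(a),d^*h^{\sE}(a))\le C(1+|y|)^2(x+y^8)^{-3/2}.
\]
The sum over $x\ge1$ is $O((1+|y|)^{-2})$, so these gaps are summable.

A critical edge either stays in one strip or passes from strip $j-1$ to
strip $j$. Since $(p(\lambda_j)-p(\lambda_{j-1}))x\ge0$, in both cases
$d\Psi^{\sE}\ge cB-C(1+|y|)$. This exceeds $cB/2$ with finitely many
exceptions. Here $d^*h^{\sE}=\ell$, so by \eqref{eq:gap} these gaps are
summable as well.

Now restrict to the sector $|y|\le3x$. There $d\Psi^{\sE}$ grows at most
polynomially, while $d^*h^0-d^*h^{\sE}$ decays exponentially by
\eqref{eq:close}. Since $F_a^*$ is H\"older continuous, the gaps relative
to $h^0$ are also summable on this sector. Moreover
$\Psi^{\sE}=y^3+O(|z|^2)$ there.

\emph{Joining the four sectors.}
Lemma~\ref{lem:side} holds for the other three sides with the same proof.
The critical edges for $\sW,\sN,\sS$ cross their tracks downward, to the
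right and to the left, respectively. By \eqref{eq:pairing}, the slope along
a strip is again a nondecreasing function of the index of the strip. So
the change of slope contributes nonnegatively on critical edges in the
half-planes $x<0$, $y>0$ and $y<0$, respectively. The construction thus
gives functions
\[
 \Psi^{\sW}=-y^3+O(|z|^2),\qquad \Psi^{\sN}=x^3+O(|z|^2),\qquad
 \Psi^{\sS}=-x^3+O(|z|^2)
\]
with summable gaps on the sectors $|y|\le-3x$, $|x|\le3y$ and $|x|\le-3y$,
outside a bounded set.

Where two sectors overlap, let $\Psi$ be the minimum of the two functions
in the first and third quadrants, and their maximum in the second and
fourth. Far from $0$, this selects $\Psi^{\sE}$ or $\Psi^{\sW}$ when
$|y|\le|x|/2$, and $\Psi^{\sN}$ or $\Psi^{\sS}$ when $|x|\le|y|/2$.
Elsewhere let $\Psi$ be the one function available, and define it
arbitrarily at the finitely many remaining vertices. The increment of a
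minimum or maximum of two functions lies between their increments. By
convexity of $g_a$, we conclude that $\mathcal G(\Psi)<\infty$.

\emph{Minimization.}
Since $h^0$ is strict, each term of $\mathcal G$ tends to infinity as
$|du(a)|\to\infty$. A minimizing sequence normalized at one vertex
therefore has a pointwise convergent subsequence. By Fatou's lemma its
limit $u$ is a minimizer. Variation at a vertex $z$ gives
\[
 \sum_{a^-=z}\varphi_a(du(a))=\sum_{a^-=z}d^*h^0(a)=0,
\]
so $u$ is a solution. Let $h$ be its conjugate. By \eqref{eq:gap},
$d^*h-d^*h^0$ is square summable. Hence \eqref{eq:close} and
\eqref{eq:strips} give
\begin{equation}\label{eq:parameters}
 h(f+e_2)-h(f)\longrightarrow-\beta\lambda_j
 \qquad\text{as }f\in T_j\text{ moves to }x=+\infty .
\end{equation}
These limits are distinct, so $u$ is not affine. They also recover the
sequence $(\lambda_j)$ from $u$. The terms with $j\ne0$ may be varied
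independently in suitable intervals, which gives the asserted family.
\end{proof}

\section{Circle patterns with constant angles}\label{sec:patterns}

Two circles of radii $1$ and $e^t$ with exterior intersection angle
$\theta\in(0,\pi)$ determine a kite whose vertices are their centers and
their intersection points. Its angle at the first center is
$2\arg(1+e^{t+i\theta})$. Let $G$ be the square grid with all angles
$\theta_a=\pi/2$, or the triangular lattice with positive angles
$\theta_1+\theta_2+\theta_3=\pi$ in its three directions. An \emph{entire
immersed pattern} is a choice of radii $e^u$ whose kites have angle sum
$2\pi$ at every center. This is \eqref{eq:network} for the odd functions
\[
 \varphi_a(t)=2\arg(1+e^{t+i\theta_a})-\theta_a .
\]
The kites glue to a flat surface, which develops into $\CC$. The pattern
is a \emph{spiral} if $u$ is affine.

The quotient $G/\Gamma$ has one vertex, so every invariant current is
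conserved. Thus $P$ is a sum of two or three pairwise nonparallel
segments. For the triangular lattice it is a hexagon, and
Theorem~\ref{thm:rigid} settles the problem of~\cite{BH}.

\begin{theorem}\label{thm:BH}
Every entire immersed hexagonal circle pattern with constant angles is a
spiral.
\end{theorem}

For the square grid $P=[-\pi/2,\pi/2]^2$. Theorem~\ref{thm:flex} gives
infinitely many parameters of planar patterns besides Schramm's
$u=cxy$. We show that every pattern other than a spiral shares the coarse
shape of his example, and deduce the answer to his question.

\begin{theorem}\label{thm:schramm}
If the surface of an entire immersed orthogonal square grid pattern
develops as the universal cover of $\CC\setminus\{0\}$, then the pattern
is a spiral.
\end{theorem}

\begin{proof}
Suppose that $u$ is not affine. We determine the blow-down of $h$, and
then find two escaping paths of finite length separated by a chain of
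large circles. Let $\delta_k$ and $\mu_k$ be the centered half-step
difference and average in the $k$th coordinate. Then
$\delta_1h=\varphi(\delta_2u)$ and $\delta_2h=-\varphi(\delta_1u)$.

\emph{The mixed difference of $h$ is square summable.}
Since $\delta_1\delta_2u=\delta_2\delta_1u$, we have
$\delta_1^2h\cdot\delta_2^2h\le0$. Put $b_k=\delta_kh$, which is bounded.
Let $\chi=\chi_0(\cdot/R)$ for a smooth cutoff $\chi_0\ge0$ equal to $1$
near $0$. Terms containing second derivatives of $\chi$ have bounded sum.
Summation by parts therefore gives
\[
 \sum\chi\bigl((\delta_1\delta_2h)^2-\delta_1^2h\,\delta_2^2h\bigr)
 =\sum\chi_x\,b_1\,\mu_1\delta_2b_2-\sum\chi_y\,b_1\,\mu_2\delta_2b_1+O(1).
\]
The product $b_1\,\mu_2\delta_2b_1$ is $\delta_2$ of a bounded function, so
the second sum is $O(1)$. Since $\delta_2b_1=\delta_1b_2$, the first sum is
$-\frac12\sum\chi_x\delta_1(b_2^2)+O(1)=O(1)$. Thus
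$\sum(\delta_1\delta_2h)^2<\infty$. In particular the sum of
$|\delta_1\delta_2h|$ over $D_R$ is $o(R)$, and every blow-down has the
form $H=H_1(x)+H_2(y)$.

\emph{The blow-down is a saddle.}
Let $e$ be one of the four unit vectors, and define $v,w$ by
\eqref{eq:vw}. If $v$ were constant, \eqref{eq:network} would make $u$
affine. So Lemma~\ref{lem:shallow} applies to some edge $a_0$. Take
$M>\sup_I|s|$ so large that $w(a_0^L)>-\varphi(M)$. For an edge $a$ in the
direction $e$ crossed by $\gamma_s$, the level $s$ lies between $du(a)$ and
$du(a+e)$. Hence all steps of $\gamma_s$ perpendicular to $e$ cross
shallow edges. A steep edge crossed by $\gamma_s$ thus separates faces $f$
and $f+e$, and $|w(f)|>\varphi(M)$. Therefore $w>\varphi(M)$ eventually on
the forward half of $\gamma_s$.

Repeat the summation over first passages in Proposition~\ref{prop:rays}
with $N=1$. For $k\ge1$, consecutive faces $g_k,g_{k+1}$ differ by exactly
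$\pm e$ unless a perpendicular step occurs between them. So the errors in
\eqref{eq:passage} now add up to $o(R_n)$. Letting $M\to\infty$ proves
\eqref{eq:rays} for all four vectors $e$. Hence
$H=\frac\pi2(\pm|x|\pm|y|)$.

The two signs differ, by the last paragraph of the proof of
Theorem~\ref{thm:rigid} with $q_0=0$. They do not depend on the sequence
$R_n$, because the limit points of $h(R,0)/R$ form an interval. After
reflecting the grid if necessary, $h(z)=\frac\pi2(|x|-|y|)+o(|z|)$.

\emph{Four monotone staircases.}
Consider the rows of the rectangle $|x|\le8R$, $R\le y\le2R$. The mean of
$\varphi(\delta_1u)=-\delta_2h$ over the rectangle tends to its upper bound
$\pi/2$. By square summability and Cauchy--Schwarz, the oscillation of this
function is $o(1)$ on all but $o(R)$ rows. So for large $R$ some row has
$\delta_1u\ge1$ throughout. In the three rotated rectangles we find in the
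same way a row with $\delta_1u\le-1$, a column on the right with
$\delta_2u\ge1$, and a column on the left with $\delta_2u\le-1$.

Take $R=2^k$ and join these rows and columns. We obtain a staircase
escaping to infinity in each quadrant. The function $u$ increases by at
least $1$ at each step of the staircases in the first and third quadrants.
It decreases by at least $1$ at each step of the other two.

\emph{The surface is not the logarithmic cover.}
Join the two increasing staircases to form a proper simple edge path $L$.
It separates the tails of the decreasing staircases, and its radii have a
lower bound $r_0>0$. Realize all these paths in the surface by the
segments between consecutive centers. Each disk of an orthogonal pattern
is covered by its four kites, so it omits $0$. Since
$r+r'-\sqrt{r^2+r'^2}\ge\frac12\min(r,r')$, the developed image of $L$
avoids the disk $|\zeta|<r_0/4$.

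The two decreasing staircases have finite length and leave every compact
subset of the surface. By the covering property their developed images
tend to $0$. Both tails thus lie in the preimage of $0<|\zeta|<r_0/4$. This
preimage is connected and disjoint from $L$, a contradiction.
\end{proof}

\section{Proof of the criterion for circle packings}\label{sec:main}

It remains to write the packing equations as a network and to identify
its polygon. The one external input is the torus case of the circle
packing theorem \cite[\S13.7]{Th}; see also \cite{St}.

\begin{theorem}[Packing a torus]\label{thm:thurston}
Every simplicial triangulation of the torus is the tangency triangulation
of a circle packing on some flat torus. The radii are unique up to a
common factor.
\end{theorem}

Apply this to a sublattice of $\Gamma$ for which the quotient of
$\mathcal T$ is simplicial. By uniqueness the resulting radii $r_0$ are
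$\Gamma$-invariant. Let $\theta_0(x,\tau)$ be the angle of this packing at
the vertex $x$ of the triangle $\tau$, and let $\rho_0(\tau)$ be the
inradius of $\tau$.

Let $G$ be the graph joining an interior point of each triangle to its
three vertices. Its faces are quadrilaterals, one for each edge of
$\mathcal T$. For the edge $a$ from $x$ to $\tau$ put
\begin{equation}\label{eq:packing}
 \varphi_a(t)=2\arctan\Bigl(e^t\,\frac{\rho_0(\tau)}{r_0(x)}\Bigr)
              -\theta_0(x,\tau).
\end{equation}
This defines a network satisfying \eqref{eq:tails}. Write $r=e^ur_0$ and
$\rho=e^u\rho_0$. Equation \eqref{eq:network} at $\tau$ says that
$\sum_{x\in\tau}2\arctan(\rho(\tau)/r(x))=\pi$. Its unique solution
$\rho(\tau)$ is the inradius of the triangle determined by $r$, and the
three terms are then the angles of that triangle. The equation at $x$ says
that the angle sum is $2\pi$. Thus solutions correspond bijectively to
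locally univalent packings, and affine solutions correspond to spirals.

\begin{proposition}\label{prop:norm}
For the network \eqref{eq:packing}, $\|z\|=\pi|z|_{\mathcal T}$.
\end{proposition}

So $P$ is $\pi$ times the polar body of the limit shape.

\begin{proof}
A dual step passes from one side of a triangle $\tau$ to another by turning
about their common vertex $x$. Its length is $\theta_0(x,\tau)$ if it turns
counterclockwise, and $\pi-\theta_0(x,\tau)$ if it turns clockwise. A
clockwise step can be replaced by two counterclockwise steps about the
other two vertices of $\tau$, with the same endpoints and the same total
length.

\emph{The lower bound.}
Let $e$ be the primitive normal of a side of $P$. By this replacement,
there is a track of class $e$ with only counterclockwise steps. It visits
no edge of $\mathcal T$ twice. One period consists of turns through angles
$\beta_1,\dots,\beta_n$ about successive vertices, and consecutive vertices
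are joined by the edge at which the pivot changes. Hence
$n\ge|e|_{\mathcal T}$ and $\|e\|=\sum\beta_k$.

Draw the track in the periodic packing, using small circular arcs about
the pivots and segments running beside the connecting edges. This is a
simple periodic curve. By Gauss--Bonnet on the quotient cylinder, its total
curvature over one period is zero. As the segments approach the edges, the
$k$th arc contributes $\beta_k$, and each segment contributes two right
turns of $\pi/2$. So $\|e\|=\pi n\ge\pi|e|_{\mathcal T}$. Between adjacent
normals $\|\cdot\|$ is linear and $|\cdot|_{\mathcal T}$ is subadditive.
Thus $\|z\|\ge\pi|z|_{\mathcal T}$ for all $z$.

\emph{The upper bound.}
Take a shortest edge path of $\mathcal T$ with $n$ edges. Turning
counterclockwise at each interior vertex gives a dual path from its first
edge to its last. The reversed edge path gives a dual path in the opposite
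direction that uses the complementary angles. The two lengths add up to
$2\pi(n-1)$. By Lemma~\ref{lem:polygon},
$\|z\|+\|-z\|\le2\pi|z|_{\mathcal T}$. With the lower bound, this gives
equality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:intro}]
By Proposition~\ref{prop:norm}, the limit shape and $P$ are centrally
symmetric polygons with the same number of sides. If the limit shape is
not a parallelogram, $P$ has at least six sides. By
Theorem~\ref{thm:rigid} every solution is affine, so every locally
univalent packing is a spiral. If the limit shape is a parallelogram, so
is $P$. Theorem~\ref{thm:flex} then gives the family of packings in (ii).
\end{proof}

\end{document}
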